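\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\sm}{\mathrm{small}}
\newcommand{\la}{\lambda}

\begin{document}

\title{Trees, Artin-Schreier towers and curves with many points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Over every non-prime finite field we construct curves with many
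rational points whose genera have bounded gaps. Over a field of
square order these curves come arbitrarily close to two thirds of the
Drinfeld-Vl\u{a}du\c{t} bound.
\end{abstract}

\maketitle

\section{Introduction}\label{SecIntr}

Let $q$ be a power of a prime $p$. Let $N_q(g)$ be the largest number
of rational points on a smooth, projective, geometrically connected
curve of genus $g$ over $\F_q$, and put
$$
A(q)=\limsup_{g\to\infty}N_q(g)/g,\qquad
A^-(q)=\liminf_{g\to\infty}N_q(g)/g.
$$
Drinfeld and Vl\u{a}du\c{t} \cite{DV} proved that
$A(q)\leq\sqrt q-1$, and Ihara's work on Shimura curves \cite{Ihara}
gives equality when $q$ is a square. The known curves which attain
this bound have sparse genera. For example, the genus grows
exponentially in a tower, and the genera of the modular curves
$X_0(N)$ form a set of density zero \cite{CWZ}. Answering a question
of Serre \cite{Serre}, Elkies, Howe, Kresch, Poonen, Wetherell and
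Zieve \cite{EHKPWZ} showed that $A^-(q)>0$ for all $q$. For square $q$
they proved
\begin{equation}\label{eq-old}
A^-(q)\geq\frac{\sqrt q-1}{2+\log_q2}\quad(q\text{ even}),\qquad
A^-(q)\geq\frac{\sqrt q-1}{2+\log_q4}\quad(q\text{ odd}),
\end{equation}
with an improvement for odd $q<417$. Whether $A^-(q)=A(q)$ is an open
problem; cf. \cite[\S6]{MXX}. The factor $1/2$ in (\ref{eq-old}) comes
from the method: the missing genera are supplied by double covers,
which at least double the genus but keep, on average, the same number
of points. As far as we know, for large square $q$ no constant
greater than $1/2$ has been obtained on any set of genera of positive
density.

\vspace{0.1in}

In this paper we obtain the constant $2/3$ on a set of genera with
bounded gaps. The construction works over all non-prime fields, and
we begin by fixing notation for it.

Write $q=st$, where $s>1$ is a power of $p$, and $t=s$ or $t=ps$
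according as $q$ is a square or not. Put
$$
\beta_0=1+\frac1{s-1}+\frac1{t-1},\qquad \beta=\beta_0+\frac1{t-1},
$$
$$
\la(q)=\frac2{\beta-1}=\frac{2(s-1)(t-1)}{2s+t-3}.
$$
If $q$ is a square, then $2/(\beta_0-1)=\sqrt q-1$ and
$\la(q)=\frac23(\sqrt q-1)$. If $q$ is not a square, then
$2/(\beta_0-1)$ is the lower bound for $A(q)$ due to Bassa, Beelen,
Garcia and Stichtenoth \cite{BBGS}, which extends Zink's bound for
$q=p^3$ \cite{Zink}. In this case $\la(q)$ is more than $(p+1)/(p+2)$
times that bound. We denote by $K=\F_q(T)$ the rational function field,
by $\infty$ the pole of $T$, and by $k$ an algebraic closure of $\F_q$.

\vspace{0.1in}

Our main result is that, for every $\la<\la(q)$, the integers $g$ with
$N_q(g)\geq\la g$ have bounded gaps (Theorem \ref{thmMain}). The
curves are covers of the affine line defined by the equations
$$
x_v^q-x_v=T\prod_{c\text{ child of }v}x_c^{\,s},
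$$
where $v$ runs through the vertices of a rooted tree. The point $T=0$
splits completely in such a cover. The ramification at $\infty$ is
controlled by a weighted count of the vertices of the tree
(Propositions \ref{propCond} and \ref{propTree}). We graft branches of
adjustable weight onto a long path, and show that the resulting genera
fill long arithmetic progressions (Proposition \ref{propAP}). Finally,
we deduce bounds which hold in every large genus (Theorem
\ref{thmEvery}). For instance, $A^-(p^3)\geq(1-o(1))p$ as
$p\to\infty$, and $A^-(4)\geq2/3$.

We do not settle whether $A^-(q)=A(q)$. The bound on the gaps depends
on $q$ and $\la$, and for large square $q$ we do not improve
(\ref{eq-old}) in \emph{every} genus; see Remark \ref{remGap}.

Several of the ideas used here have predecessors. When the tree is a
path, the equations are of the kind which describe level structure at
infinity on Drinfeld modules \cite{Drinfeld}. Reading off
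ramification from the splitting of a cover over a disc is the point of
view of Abbes and Saito \cite{AS}. Sums of negative powers of $p$
similar to our weights occur in Abrashkin's description of the
ramification filtration \cite{Abrashkin}. Van der Geer and van der
Vlugt \cite{GV} prescribed the genus of a fibre product of
Artin-Schreier curves through its binary digits. Our proofs do not
rely on the results of these papers.

\section{Preliminaries}

\subsection{Trees}\label{SecT}

By a \textit{tree} we mean a rooted tree, possibly infinite, in which
each vertex has at most two children. A vertex with two children is a
\textit{branch vertex}. If $v$ is a vertex of $\cT$, then $\cT_v$ is
the subtree formed by $v$ and its descendants.

\begin{defn}
Suppose the geodesic from $v$ to $w$ consists of $i$ steps towards the
root followed by $j$ steps away from it. Put
$\omega(v,w)=s^{-i}t^{-j}$, and
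$$
W(v)=\sum_{w\in\cT_v}\omega(v,w),\qquad
B_\cT(v)=\sum_{w\in\cT}\omega(v,w).
$$
\end{defn}

These sums will converge for all the trees we use. Clearly
\begin{equation}\label{eq-W}
W(v)=1+\frac1t\sum_{c\text{ child of }v}W(c).
\end{equation}
If $o$ is the root, then $B_\cT(o)=W(o)$. If $c$ is a child of $o$, and
$v\in\cT_c$ is at distance $d$ from $o$, then
\begin{equation}\label{eq-B}
B_\cT(v)=B_{\cT_c}(v)+s^{-d}\bigl(W(o)-W(c)/t\bigr)>B_{\cT_c}(v).
\end{equation}

Let $a\geq3$ be an integer. A tree is \textit{$a$-sparse} if any two
distinct branch vertices are at distance at least $a$. In such a tree
at most one branch vertex lies at distance less than $a/2$ from a
given vertex.

\begin{lem}\label{lemSparse}
There is a function $\eta(a)$, tending to $0$ as $a\to\infty$, such
that every vertex $v$ of an $a$-sparse tree $\cT$ satisfies
$$
B_\cT(v)\leq\beta_0+\frac{\omega(v,w)}{t-1}+\eta(a)\leq\beta+\eta(a).
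$$
Here $w$ is the branch vertex at distance less than $a/2$ from $v$, and
the term containing $w$ is omitted if there is no such vertex.
\end{lem}
\begin{proof}
The vertices at distance less than $a/2$ from $v$ lie on a vertical
path through $v$, and on one further path descending from $w$. These
contribute at most $\beta_0$ and $\omega(v,w)/(t-1)$, respectively. A
geodesic of length $j$ contains at most $1+j/a$ branch vertices. Hence
there are at most $6\cdot2^{j/a}$ vertices at distance $j$ from $v$,
and each contributes at most $2^{-j}$. We can take
$\eta(a)=6\sum_{j\geq a/2}2^{-j(1-1/a)}$.
\end{proof}

By adding one leaf we can force $B_\cT$ to attain its maximum at a
prescribed branch vertex, and nowhere else.

\begin{lem}\label{lemPeak}
Let $\kappa$ be an integer with $s^\kappa\geq t$, and put
$\delta=t^{-\kappa-1}$. The following holds if $a$ is large enough in
terms of $q$ and $\kappa$. Let $\cT'$ be an $a$-sparse tree. Let $z$ be
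a branch vertex with at least $a-1$ ancestors, such that both branches
at $z$ contain a vertex at distance $a$ from $z$. Let $\cT$ be obtained
by giving a new child $x$ to a descendant $x'$ of $z$ at distance
$\kappa$ from $z$. Then
$$
\beta+2\delta/3\leq B_\cT(z)\leq\beta+2\delta,\qquad
B_\cT(v)\leq\beta+\delta/3\quad\text{for }v\neq z.
$$
\end{lem}
\begin{proof}
For $v\in\cT'$ we have $B_\cT(v)=B_{\cT'}(v)+\omega(v,x)$, and
$\omega(z,x)=\delta$. By Lemma \ref{lemSparse} and the assumptions on
$z$,
$$
1+\sum_{i=1}^{a-1}s^{-i}+2\sum_{i=1}^{a}t^{-i}\leq
B_{\cT'}(z)\leq\beta+\eta(a).
$$
Both sides tend to $\beta$, which proves the claim about $z$.

If $v$ is at distance at least $a/2$ from $z$, then
$\omega(v,x)\leq2^{\kappa+1-a/2}$, and Lemma \ref{lemSparse} gives the
claim for $v$. Now let $v\in\cT'$, $v\neq z$, be at distance less than
$a/2$ from $z$. By the same lemma, it is enough to check that
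\begin{equation}\label{eq-near}
\frac{\omega(v,z)}{t-1}+\omega(v,x)\leq\frac1{t-1}.
\end{equation}
If $v$ is $x'$ or a descendant of $x'$, then
$\omega(v,z)\leq s^{-\kappa}\leq1/t$ and $\omega(v,x)\leq1/t$.
Otherwise $\omega(v,z)\leq1/2$ and
$\omega(v,x)\leq t^{-2}\leq1/(2(t-1))$. In both cases (\ref{eq-near})
follows. Finally,
$B_\cT(x)=1+B_{\cT'}(x')/s\leq1+(\beta+\eta(a))/s\leq\beta+\eta(a)$.
\end{proof}

\subsection{Covers of the affine line}\label{SecC}

\begin{defn}
A finite separable extension $F/K$ is \textit{good} if it is
unramified outside $\infty$ and the place $T=0$ splits completely in it.
\end{defn}

Composita and subextensions of good extensions are good. A good
extension $F$ has at least $[F:K]$ rational places, so its constant
field is $\F_q$. Its genus is given by
\begin{equation}\label{eq-genus}
2g(F)-2=\sum_P\ord_P(dT),
\end{equation}
where $P$ runs through the places of $Fk$ above $\infty$.

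Let $C$ be the completion of an algebraic closure of $k((1/T))$, and
let $\deg$ be the negative of its valuation, normalized by $\deg T=1$.
Let $R=C\langle\xi\rangle$ be the ring of power series which converge
on the closed unit disc. The degree $\deg H$ of $H\in R$ is the largest
of the degrees of its coefficients. We call $H$ \textit{small} if
$\deg H<0$. The units of $R$ are the elements $c(1+\sm)$ with
$c\in C^\times$. For this fact, and for the Weierstrass preparation
theorem, see \cite[\S\S5.1-5.2]{BGR}. Put $\wp(H)=H^p-H$.

\begin{lem}\label{lemWp}
Every small element of $R$ lies in $\wp(R)$. If $\deg c\geq0$, then
$c\xi(1+\sm)$ and, more generally, $c\xi+H$ with $\deg H<\deg c$, do
not lie in $\wp(R)$.
\end{lem}
\begin{proof}
A small $H$ equals $\wp(-\sum_{j\geq0}H^{p^j})$. Suppose
$c\xi+H=\wp(G)$. Then $\deg G\geq0$. If $\deg G>0$, the leading form of
$\wp(G)$ is a polynomial in $\xi^p$. If $\deg G=0$, the reduction of
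$\wp(G)$ in $k[\xi]$ is constant or has degree divisible by $p$. Either
case is impossible.
\end{proof}

Let $u$ be a positive rational number, and choose $\alpha\in C$ with
$\deg\alpha=1-u$. Let $F/K$ be good, and fix an embedding of $Fk$ into
$C$ over $k(T)$, which we omit from the notation. By Hensel's lemma
there is a unique $k$-algebra homomorphism
$$
Fk\to C[[\xi]],\qquad h\mapsto\tilde h,
$$
such that $\tilde T=T+\alpha\xi$ and $\tilde h(0)=h$.

\begin{defn}
$F$ \textit{converges at depth $u$} if $\tilde h\in R$ for every
$h\in Fk$ and every embedding.
\end{defn}

The non-zero polynomials in $T$ are mapped to units of $R$, so it is
enough to test this condition on generators of $F/K$. It passes to
subextensions, to composita, and to larger values of $u$. If it holds,
then every $h\neq0$ is mapped to a unit of $R$, and therefore
\begin{equation}\label{eq-unit}
\tilde h=h(1+\sm).
\end{equation}

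\begin{prop}\label{propCond}
Let $F$ be a good extension which converges at depth $u_0$. Let
$b>u_0$ be rational, and let $f\in F$ be such that $f/T$ is integral
over $\F_q[T]$. Assume that at depth $b$, for every embedding,
$$
\tilde f-f=c\,\xi^{p^j}+\sm\qquad\text{for some $j\geq0$ and $c\in C$
with }\deg c=0.
$$
Let $F'=F(z)$, where $z^q-z=f$. Then $F'$ is good, $[F':F]=q$, and
$$
2g(F')-2=2g(F)-2+(q-1)(b-1)[F:K].
$$
\end{prop}
\begin{proof}
It is clear that $F'$ is good. Let $P$ be a place of $Fk$ above
$\infty$, with ramification index $e(P)$ and uniformizer $\pi\in Fk$.
Fix an embedding which induces $P$, and put $\nu=\ord_P(dT)$.

First we work at depth $u_0$. Write
$\tilde\pi=\pi+\sum_{i\geq1}a_i\xi^i$, so that
$a_1=\alpha\,d\pi/dT\neq0$. Let $\xi_0$ be a point of the closed unit
disc. By (\ref{eq-unit}), $h\mapsto\tilde h(\xi_0)$ is an embedding
which preserves degrees. It extends by continuity to $k((\pi))$, so it
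is determined by $\tilde\pi(\xi_0)$. It sends $T$ to $T+\alpha\xi_0$.
Hence $\tilde\pi$ is injective on the disc. This implies
$\deg a_i\leq\deg a_1$ for all $i$. Indeed, otherwise, by Weierstrass
preparation, $\tilde\pi$ would take infinitely many values with total
multiplicity at least $2$, while its derivative has only finitely many
zeros.

Passing to depth $b$ lowers $\deg a_i$ by $i(b-u_0)$. Thus, at depth $b$,
\begin{equation}\label{eq-pi}
\tilde\pi/\pi-1=c_\pi\xi(1+\sm),\qquad
\deg c_\pi=1-b+\frac{1+\nu}{e(P)}<0.
\end{equation}

Let $\gamma\in\F_q^\times$. Write $\gamma f=f_0+f_1+\wp(h)$, where
$h\in Fk$, $\ord_P(f_1)\geq0$, and $f_0$ is either zero or a polynomial
in $\pi^{-1}$ of degree $\mu$ prime to $p$. By (\ref{eq-unit}),
$\tilde f_1-f_1$ is small. Let $c_1$ be the $p^j$-th root of $\gamma c$.
Then $\deg c_1=0$, and the hypothesis on $f$ gives
$$
c_1\xi-(\tilde f_0-f_0)\in\wp(R).
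$$
By Lemma \ref{lemWp}, $f_0\neq0$. Since $p\nmid\mu$, (\ref{eq-pi}) gives
$\tilde f_0-f_0=c_0\xi(1+\sm)$ with $c_0=-\mu f_0c_\pi$. Applying Lemma
\ref{lemWp} again, we see that $\deg c_0$ is neither negative nor
positive. Therefore
$$
\mu+1+\nu=e(P)(b-1).
$$

In particular, $\mu$ does not depend on $\gamma$. Hence $F'k/Fk$ has
degree $q$, and it is totally ramified at $P$ with different exponent
$(q-1)(\mu+1)$; cf. \cite[\S3.7]{Stichtenoth}. At the place above $P$
the order of $dT$ is
$$
q\nu+(q-1)(\mu+1)=\nu+(q-1)(b-1)e(P).
$$
Now sum over $P$ and use (\ref{eq-genus}).
\end{proof}

\section{The equations of a tree}\label{SecE}

A \textit{labelling} of a tree $\cT$ is a family $(x_v)$ of elements of
$C$ such that
\begin{equation}\label{eq-tree}
x_v^q-x_v=f_v:=T\prod_{c\text{ child of }v}x_c^{\,s}
\end{equation}
and $\deg x_v=W(v)/q$ for all $v$. Note that then $\deg f_v=W(v)$. If
$\cT$ is finite, the condition on degrees follows from (\ref{eq-tree})
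and (\ref{eq-W}). In that case the $x_v$ are integral over $\F_q[T]$,
and they generate a good extension of $K$ whose degree is a power of $p$.

\begin{prop}\label{propTree}
Let $(x_v)$ be a labelling of a tree $\cT$ with root $o$.
\begin{enumerate}
\item Suppose $u>\sup_vB_\cT(v)$. Then there are $X_v\in R$, with
$X_v(0)=x_v$, which satisfy (\ref{eq-tree}) with $T+\alpha\xi$ in place
of $T$. The series $X_v$ depends only on the labelled tree $\cT_v$. If
$\cT$ is finite, the field generated by the $x_v$ converges at depth $u$.
\item Suppose $\cT$ is finite, and $B_\cT$ attains its maximum $b$ at
exactly one vertex, at distance $d$ from $o$. Then at depth $b$
$$
\tilde f_o-f_o=c\,\xi^{s^d}+\sm,\qquad\deg c=0.
$$
\end{enumerate}
\end{prop}
\begin{proof}
For small $H$ put $\Phi(H)=-\sum_{j\geq0}H^{q^j}$. Then
$\Phi(H)^q-\Phi(H)=H$ and $\Phi(H)=-H(1+\sm)$. Put $X_v^{(0)}=x_v$,
$G_v^{(-1)}=f_v$, and for $i\geq0$ define
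$$
G_v^{(i)}=(T+\alpha\xi)\prod_c\bigl(X_c^{(i)}\bigr)^s,\qquad
X_v^{(i+1)}=X_v^{(i)}+\Phi\bigl(G_v^{(i)}-G_v^{(i-1)}\bigr).
$$
Thus $(X_v^{(i+1)})^q-X_v^{(i+1)}=G_v^{(i)}$. We claim that
\begin{equation}\label{eq-diff}
G_v^{(i)}-G_v^{(i-1)}=\sum_wc_{v,w}\,\xi^{s^i}(1+\sm),\qquad
\deg c_{v,w}=s^i\bigl(B_{\cT_v}(w)-u\bigr),
\end{equation}
where $w$ runs through the vertices of $\cT_v$ at distance $i$ from
$v$. Under the assumption of (1) all these terms are small, so the
claim also shows that the recursion makes sense.

For $i=0$ the left side is $(\alpha/T)f_v\xi$, which has degree
$W(v)-u$. Let $i\geq1$. By induction, $X_c^{(i)}-x_c$ and
$X_c^{(i-1)}-x_c$ are small. Since $\deg x_c>0$, we get
$$
G_v^{(i)}-G_v^{(i-1)}=\sum_cf_v
\left(\frac{X_c^{(i)}-X_c^{(i-1)}}{x_c}\right)^{s}(1+\sm).
$$
Substitute (\ref{eq-diff}) for $c$ and $i-1$, and use the additivity of
the $s$-th power. The term belonging to $w\in\cT_c$ has degree
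$$
W(v)-W(c)/t+s^i\bigl(B_{\cT_c}(w)-u\bigr),
$$
which equals $s^i(B_{\cT_v}(w)-u)$ by (\ref{eq-B}). This proves the
claim.

In case (1) the degrees in (\ref{eq-diff}) tend to $-\infty$, so
$X_v^{(i)}$ converges to a series $X_v$ with the required properties.
If $\cT$ is finite, the Jacobian matrix of (\ref{eq-tree}) is minus the
identity, so $X_v=\tilde x_v$ by the uniqueness in Hensel's lemma. This
applies to every embedding, which proves (1).

In case (2) take $u=b$. By (\ref{eq-B}), part (1) applies to $\cT_c$
for each child $c$ of $o$, and the proof of (\ref{eq-diff}) remains
valid for $v=o$. Summing over $i$ gives an expression for
$\tilde f_o-f_o$ in which one term has degree $0$ and all the others
are small.
\end{proof}

\begin{example}
Let $t=ps$, and let $\cT$ consist of a root with one child. The
equations are $x^q-x=T$ and $z^q-z=Tx^s$. The function $B_\cT$ equals
$1+1/t$ at the root and $1+1/s$ at the child. Propositions
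\ref{propCond} and \ref{propTree} give the genus $(q-1)t/2$. This can
be checked directly: for $\gamma\in\F_q^\times$ the function
$\gamma Tx^s=\gamma(x^{q+s}-x^{s+1})$ is Artin-Schreier equivalent to a
polynomial in $x$ of degree $t+1$.
\end{example}

Finite trees give only extensions of $p$-power degree. To obtain other
degrees we use a periodic tree.

\begin{prop}\label{propCycle}
Let $u>\beta+\eta(a)$. Let $l$ be a prime which does not divide
$p(s-1)(t-1)$, and let $L\geq1$. There is a good Galois extension $E/K$
which converges at depth $u$ and whose degree is divisible by $l^L$.
\end{prop}
\begin{proof}
Choose $m\geq a$ with $p^m\equiv1\pmod{l^L}$, and consider the system
\begin{equation}\label{eq-cycle}
y^q-y=T,\qquad w_1^q-w_1=T(yw_m)^s,\qquad
w_i^q-w_i=Tw_{i-1}^s\quad(2\leq i\leq m).
\end{equation}
It defines a finite \'etale $\F_q[T]$-algebra of rank $q^{m+1}$, and its
solutions at $T=0$ are all rational. Hence its solutions in $C$
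generate a good Galois extension $E$ of $K$. We have $\deg y=1/q$, and
$K(y)$ converges at depth $u$ by Proposition \ref{propTree}. Consider a
solution in which the $w_i$ are not all zero. There are two cases.

Suppose the right side of the equation for some $w_i$ has positive
degree. Going around the cycle, we see that all $w_i$ have positive
degree. Let $\cT$ be the infinite descending path labelled periodically
by $w_m,w_{m-1},\dots,w_1,w_m,\dots$, with a leaf labelled $y$ attached
at each occurrence of $w_1$. This tree is $a$-sparse. The numbers
$q\deg w_i$ satisfy the equations (\ref{eq-W}), which have a unique
periodic solution, so we have a labelling of $\cT$, and
\begin{equation}\label{eq-big}
q\deg w_1=\frac t{t-1}+\frac{t^{m-1}}{t^m-1}.
\end{equation}
Lemma \ref{lemSparse} and Proposition \ref{propTree} provide a periodic
family of series in $R$. It solves (\ref{eq-cycle}) with $T+\alpha\xi$
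in place of $T$, so $\tilde w_i\in R$ by Hensel's lemma.

Now suppose that none of these right sides has positive degree. Then
all $w_i$ have negative degree, and each has the same degree as the
right side of its equation. In particular no $w_i$ is zero, and solving
for the degrees gives
\begin{equation}\label{eq-small}
\deg w_1=-\frac1{s-1}-\frac1{t(s^m-1)}.
\end{equation}
The ratios $V_i=\tilde w_i/w_i$ are characterized by $V_i(0)=1$ and
$$
V_i=A_iV_{i-1}^{\,s}\,\frac{1-w_i^{q-1}}{1-w_i^{q-1}V_i^{q-1}},
$$
where $V_0=V_m$, $A_1=(\tilde T/T)(\tilde y/y)^s$, and $A_i=\tilde T/T$
for $i\geq2$. Choose $\epsilon>0$ with $\deg(A_i-1)\leq-\epsilon$ for
all $i$. Since $s$ is a power of $p$ and $\deg w_i<0$, the right side is
a contraction of the set of $(V_i)\in R^m$ with $V_i(0)=1$ and
$\deg(V_i-1)\leq-\epsilon$. Its fixed point shows that
$\tilde w_i\in R$.

Thus $E$ converges at depth $u$. Solutions with non-zero $w_i$ exist,
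and by (\ref{eq-big}) and (\ref{eq-small}) the denominator of
$\deg w_1$ is divisible by $l^L$ for each of them. Hence $l^L$ divides
the ramification index of $\infty$ in $E$, and therefore $[E:K]$.
\end{proof}

\section{The set of genera}\label{SecG}

Fix $\kappa$ and $\delta=t^{-\kappa-1}$ as in Lemma \ref{lemPeak}. Fix
$a$ for which that lemma holds and $\eta(a)\leq\delta/3$.

First we construct the branches of adjustable weight. Put $I=3q^a$, and
choose $r$ with $2^r\geq2I$. Consider the tree whose leaves are at
distance $ra+1$ from the root, and whose branch vertices are exactly
the vertices at distances $a,2a,\dots,ra$ from the root. It has $2^r$
leaves. For an integer $e$ with $|e|\leq I$, let $\cY_e$ be obtained by
giving a child to $e+I$ of these leaves. This tree is $a$-sparse. If
$y_e$ is its root and $h=ra+2$, then
\begin{equation}\label{eq-digit}
W(y_e)=W(y_0)+e\,t^{-h}.
\end{equation}

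Next, let $e_1,e_2,\dots$ be integers with $|e_j|\leq I$. We define
trees $\cZ_n$ with roots $z_n$ as follows.
\begin{itemize}
\item $\cZ_0$ consists of $z_0$, two paths of $a$ vertices descending
from $z_0$, and one extra leaf attached to a vertex at distance
$\kappa$ from $z_0$.
\item For $n\geq1$, the vertex $z_n$ has the child $z_{n-1}$. If $n=ja$,
it also has a second child, which is the root of a copy of $\cY_{e_j}$.
\end{itemize}
Without the extra leaf, $\cZ_n$ is $a$-sparse. By Lemma \ref{lemPeak},
for $n\geq a-1$ the function $B_{\cZ_n}$ attains its maximum $b_n$ only
at $z_0$, and
\begin{equation}\label{eq-bn}
\beta+2\delta/3\leq b_n\leq\beta+2\delta.
\end{equation}
By (\ref{eq-W}) and (\ref{eq-B}), $b_n-b_{n-1}$ equals
$s^{-n}(1+W(y_{e_j})/t)$ if $n=ja$, and $s^{-n}$ otherwise. So $b_n$ is
strictly increasing. If $b_n^0$ denotes its value when all the $e_j$
are zero, then (\ref{eq-digit}) gives
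\begin{equation}\label{eq-lin}
b_n=b_n^0+t^{-h-1}\sum_{ja\leq n}e_js^{-ja}.
\end{equation}
Put $\theta=\lim b_n^0-1$, so that $0<\theta\leq\beta-1+2\delta$.

Fix labellings of $\cZ_{a-1}$ and of all the $\cY_e$, and let $M$ be the
field which they generate over $K$. It is a good extension of $p$-power
degree. By Lemma \ref{lemSparse} and Proposition \ref{propTree}, it
converges at every depth greater than $b_{a-1}$.

\begin{lem}\label{lemDigits}
Let $J\geq1$, and put $v_j=(q^{a(J-j)+1}-1)/(q-1)$ for $1\leq j\leq J$.
Every integer of absolute value at most $v_1$ can be written as
$$
\sum_{j=1}^Je_j\,t^{a(j-1)}v_j\qquad\text{with }|e_j|\leq I.
$$
\end{lem}
\begin{proof}
Note that $v_j$ is prime to $p$, that $v_J=1$, and that
$v_j\leq2q^av_{j+1}$. Let $S_1$ be the given integer. Suppose $j<J$, and
we have an integer $S_j$ with $|S_j|\leq2q^av_j$. Choose $e_j$ with
$$
e_jv_j\equiv S_j\pmod{t^a},\qquad|e_j-S_j/v_j|\leq t^a.
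$$
Then $|e_j|\leq I$, and the integer $S_{j+1}=(S_j-e_jv_j)/t^a$ satisfies
$|S_{j+1}|\leq v_j\leq2q^av_{j+1}$. Finally, take $e_J=S_J$.
\end{proof}

The point of the next proposition is that $\theta$ and $\rho$ do not
depend on $F$.

\begin{prop}\label{propAP}
There is $\rho$, with $0<\rho\leq\delta$, which has the following
property. Let $F\supset M$ be a good extension which converges at every
depth greater than $b_{a-1}$. Put
$$
U=[F:K](q-1)s^{-a}t^{-h-1},\qquad n_J=[F:K]\,q^{a(J-1)+1}.
$$
If $J$ is large enough, then for every real $x$ with
$\theta n_J\leq x\leq(\theta+\rho)n_J$ there is a good extension of $K$
of degree $n_J$ whose genus $g$ satisfies $|2g-2-x|\leq U$.
\end{prop}
\begin{proof}
Choose $e_1,\dots,e_J$. We extend the labelling of $\cZ_{a-1}$ to
$\cZ_{aJ}$, using the fixed labellings on the copies of the $\cY_e$. Put
$F_{a-1}=F$, and for $a\leq n\leq aJ$ let $F_n=F_{n-1}(x_{z_n})$. By
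Proposition \ref{propTree}(1), $F_{n-1}$ converges at every depth
greater than $b_{n-1}$. Since $b_n>b_{n-1}$, Proposition
\ref{propTree}(2) shows that Proposition \ref{propCond} applies to
$F_n/F_{n-1}$ with $b=b_n$. Hence $F_{aJ}$ is good of degree $n_J$, and
$$
2g(F_{aJ})-2=2g(F)-2+(q-1)[F:K]\sum_{n=a}^{aJ}q^{n-a}(b_n-1).
$$
Let $\chi_J$ be the value of this expression when all the $e_j$ are
zero. Then $\chi_J/n_J\to\theta$ as $J\to\infty$. By (\ref{eq-lin}), the
coefficient of $e_j$ is
$$
[F:K]\,t^{-h-1}s^{-ja}\bigl(q^{aJ-a+1}-q^{ja-a}\bigr)=U\,t^{a(j-1)}v_j.
$$
By Lemma \ref{lemDigits}, $2g(F_{aJ})-2$ takes all the values
$\chi_J+US$, where $S$ is an integer with $|S|\leq v_1$. Now
$$
Uv_1\geq Uq^{a(J-1)}=\rho_0n_J,\qquad\text{where }
\rho_0=(1-1/q)s^{-a}t^{-h-1}.
$$
So we can take $\rho=\min(\delta,\rho_0/2)$.
\end{proof}

\begin{thm}\label{thmMain}
Assume $q$ is not a prime, and let $\la<\la(q)$. There is a constant
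$c=c(q,\la)$ such that every interval of length $c$ in $[0,\infty)$
contains an integer $g$ with $N_q(g)\geq\la g$.
\end{thm}
\begin{proof}
Choose $\kappa$ so large that $\la<2/(\beta-1+3\delta)$, and keep the
notation of this section. Let $l$ be a prime which does not divide
$p(s-1)(t-1)$. The ratio $\log l/\log q^a$ is irrational. Hence there is
$L$ such that, for every positive real $y$, the interval
$[y,(1+\rho/\theta)y]$ contains a number $l^iq^{aj}$ with
$0\leq i\leq L$ and $j\in\mathbb Z$.

Let $E$ be given by Proposition \ref{propCycle} for $u=b_{a-1}$, which
is allowed by (\ref{eq-bn}). Since $[M:K]$ is a power of $p$, the order
of $\Gal(EM/M)$ is divisible by $l^L$. So this group has subgroups of
orders $1,l,\dots,l^L$. Their fixed fields are extensions
$M_0,\dots,M_L$ of $M$, which we number so that $[M_i:K]=Dl^i$, where
$D=[EM:K]/l^L$. Each $M_i$ satisfies the assumptions of Proposition
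\ref{propAP}. Let $U^*$ be the largest of the corresponding numbers $U$.

Let $x$ be large. By the choice of $L$, there are $i$ and $J$ such that
$n=Dl^iq^{a(J-1)+1}$ satisfies $\theta n\leq x\leq(\theta+\rho)n$.
Moreover, $J$ tends to infinity with $x$. Proposition \ref{propAP},
applied to $M_i$, gives a curve of genus $g$, where $|2g-2-x|\leq U^*$,
with at least $n$ rational points. We have
$$
n\geq\frac x{\theta+\rho}\geq\frac{2g-2-U^*}{\beta-1+3\delta}\geq\la g
$$
once $x$ is large enough. This proves the theorem for intervals far
from $0$, and the remaining intervals are handled by enlarging $c$.
\end{proof}

\begin{cor}\label{corMain}
Let $\epsilon>0$. Each of the following inequalities holds for a set of
$g$ with bounded gaps, and in particular of positive lower density:
\begin{enumerate}
\item $N_q(g)\geq\left(\frac23(\sqrt q-1)-\epsilon\right)g$, if $q$ is a
square;
\item $N_q(g)\geq\left(\frac{2(p^2-1)}{p+3}-\epsilon\right)g$, if $q=p^3$.
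\end{enumerate}
\end{cor}

For comparison, Zink's bound for the upper limit is
$A(p^3)\geq2(p^2-1)/(p+2)$.

\begin{rem}\label{remGap}
For fixed $F$ and $J$, all the genera in Proposition \ref{propAP} are
congruent modulo $U/2$, and we have no control over their residue
class. This is why the proof does not give $A^-(q)\geq\la(q)$. The loss
from $2/(\beta_0-1)$ to $\la(q)$ has a different source: it is the cost
of the third edge at a branch vertex.
\end{rem}

\section{Curves of every genus}\label{SecEvery}

The \textit{dense Ihara constant} $A'(q)$, introduced by
Randriambololona (cf. \cite[\S6]{Survey}), is the supremum of the
numbers $\gamma$ for which there are curves $X_i$ over $\F_q$, of genera
$g_i\to\infty$, with $g_{i+1}/g_i\to1$ and $\#X_i(\F_q)\geq\gamma g_i$.
For square $q$, Shimura curves give $A'(q)=\sqrt q-1$
\cite[\S3.3]{EHKPWZ}. Theorem \ref{thmMain} shows that
\begin{equation}\label{eq-dense}
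A'(q)\geq\la(q)
\end{equation}
for every non-prime $q$.

We pass from $A'(q)$ to $A^-(q)$ by the double cover method of
\cite{EHKPWZ}. The first two bounds below have the same form as
(\ref{eq-old}), and we claim no novelty for them. For the third we
require, in addition, that the rational points split.

\begin{prop}\label{propDouble}
Let $0<\gamma<A'(q)$. If $q$ is odd, then
$A^-(q)\geq\gamma/(2+\log_q4)$. If $q$ is even, then
$$
A^-(q)\geq\frac\gamma{2+\log_q2}\qquad\text{and}\qquad
A^-(q)\geq\frac{2\gamma}{2+(\gamma+1)\log_q2}.
$$
\end{prop}
\begin{proof}
Let $X$ be a curve of large genus $g$, with function field $F$ and with
a set $\Sigma$ of $\lceil\gamma g\rceil$ rational points. By
\cite[Lem. 2.1]{EHKPWZ}, $X$ has more than $(q^d-(6g+3)q^{d/2})/d$
places of degree $d$. Fix $\epsilon>0$. We will construct double covers
of $X$ of genus $2g-1+d$ for all $d\geq(\tau+\epsilon)g$, with a
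suitable constant $\tau$. Note that either a double cover or its
quadratic twist has at least $\#\Sigma$ rational points.

Let $q$ be odd, and $\tau=\log_q4$. There are more than $4^g$ places of
degree $d$, so two of them, $P$ and $P'$, have difference in
$2\,\Pic^0(X)$. If $f$ has divisor $P-P'+2D$, then $F(\sqrt f)$ has
genus $2g-1+d$.

Let $q$ be even, and $\tau=\log_q2$. Let $P$ be a place of degree $d$.
Write $H^1(X,\cO_X)=\A/(F+\cO)$, where $\A$ is the adele ring of $F$ and
$\cO$ is the ring of integral adeles. Vectors in this space which are
fixed by Frobenius and independent over $\F_2$ are independent over
$\F_q$. Hence the kernel of $\wp$ on it, and so also the cokernel, has
order at most $2^g$. The $q^d$ principal parts at $P$ with at most a
simple pole map to this cokernel. The kernel $Z$ of this map has order
at least $q^d2^{-g}>1$. For $z\in Z$ choose $f_z\in F$, additively in
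$z$, with $f_z-z\in\wp(\A)+\cO$. If $z\neq0$, the cover $y^2+y=f_z$ has
conductor $2P$, so its genus is $2g-1+d$.

The splitting of a rational point in this cover is one $\F_2$-linear
condition on $z$. Hence, if we take $\tau=(\gamma+1)\log_q2$ instead,
there is $z\neq0$ for which every point of $\Sigma$ splits. This cover
has at least $2\#\Sigma$ rational points.

Finally, let $X$ run through a sequence as in the definition of $A'(q)$.
Every large integer is of the form $2g_i-1+d$, where
$d\geq(\tau+\epsilon)g_i$ and $d/g_i$ is arbitrarily close to
$\tau+\epsilon$. Letting $\epsilon\to0$ gives the three bounds.
\end{proof}

\begin{thm}\label{thmEvery}\hfill
\begin{enumerate}
\item If $q$ is not a prime, then
$$
A^-(q)\geq\frac{\la(q)}{2+\log_q4}\quad(q\text{ odd}),\qquad
A^-(q)\geq\frac{\la(q)}{2+\log_q2}\quad(q\text{ even}).
$$
In particular, $A^-(p^3)\geq(1-o(1))p$ as $p\to\infty$.
\item $A^-(4)\geq2/3$, $A^-(16)\geq2$, $A^-(64)\geq21/5$ and
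$A^-(256)\geq15/2$.
\end{enumerate}
\end{thm}
\begin{proof}
Part (1) follows from (\ref{eq-dense}) and Proposition
\ref{propDouble}. For part (2), let $\gamma$ tend to $\sqrt q-1$ in the
last bound of that proposition.
\end{proof}

Part (1) is of interest when $q$ is not a square, where the general
bound in \cite{EHKPWZ} is of order $\log q$. For the four fields in part
(2), the bounds (\ref{eq-old}) are $2/5$, $4/3$, $42/13$ and $120/17$,
respectively.

\begin{thebibliography}{99}

\bibitem{AS} A. Abbes and T. Saito, \textit{Ramification of local fields
with imperfect residue fields}, Amer. J. Math. \textbf{124} (2002),
879--920.

\bibitem{Abrashkin} V. Abrashkin, \textit{Ramification filtration of the
Galois group of a local field}, Amer. Math. Soc. Transl. Ser. 2
\textbf{166} (1995), 35--100.

\bibitem{Survey} S. Ballet, J. Chaumine, J. Pieltant, M. Rambaud,
H. Randriambololona and R. Rolland, \textit{On the tensor rank of
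multiplication in finite extensions of finite fields and related issues
in algebraic geometry}, arXiv:1906.07456.

\bibitem{BBGS} A. Bassa, P. Beelen, A. Garcia and H. Stichtenoth,
\textit{Towers of function fields over non-prime finite fields}, Mosc.
Math. J. \textbf{15} (2015), 1--29.

\bibitem{BGR} S. Bosch, U. G\"untzer and R. Remmert,
\textit{Non-Archimedean analysis}, Springer, 1984.

\bibitem{CWZ} J. Csirik, J. Wetherell and M. Zieve, \textit{On the
genera of $X_0(N)$}, arXiv:math/0006096.

\bibitem{Drinfeld} V. Drinfeld, \textit{Elliptic modules II}, Math. USSR
Sbornik \textbf{31} (1977), 159--170.

\bibitem{DV} V. Drinfeld and S. Vl\u{a}du\c{t}, \textit{Number of points
of an algebraic curve}, Funct. Anal. Appl. \textbf{17} (1983), 53--54.

\bibitem{EHKPWZ} N. Elkies, E. Howe, A. Kresch, B. Poonen, J. Wetherell
and M. Zieve, \textit{Curves of every genus with many points, II:
Asymptotically good families}, Duke Math. J. \textbf{122} (2004),
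399--422.

\bibitem{GV} G. van der Geer and M. van der Vlugt, \textit{On the
existence of supersingular curves of given genus}, J. Reine Angew. Math.
\textbf{458} (1995), 53--61.

\bibitem{Ihara} Y. Ihara, \textit{Some remarks on the number of rational
points of algebraic curves over finite fields}, J. Fac. Sci. Univ. Tokyo
Sect. IA Math. \textbf{28} (1981), 721--724.

\bibitem{MXX} L. Ma, C. Xing and Z. Xing, \textit{Asymptotically optimal
bounds for abelian automorphism groups and rational places of function
fields over finite fields}, arXiv:2612.33154.

\bibitem{Serre} J.-P. Serre, \textit{Sur le nombre des points rationnels
d'une courbe alg\'ebrique sur un corps fini}, C. R. Acad. Sci. Paris
S\'er. I Math. \textbf{296} (1983), 397--402.

\bibitem{Stichtenoth} H. Stichtenoth, \textit{Algebraic function fields
and codes}, 2nd ed., Springer, 2009.

\bibitem{Zink} T. Zink, \textit{Degeneration of Shimura surfaces and a
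problem in coding theory}, Lecture Notes in Comput. Sci. \textbf{199},
Springer, 1985, 503--511.

\end{thebibliography}

\end{document}
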